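\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{fact}{Fact}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lact}{\triangleright}
\newcommand{\ract}{\triangleleft}

\begin{document}
\title{Vassiliev and Quantum Invariants of Virtual Braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bar-Natan proved that the invariants coming from quantum $gl(N)$ separate braids. We prove that they separate virtual braids. The main step shows that every Vassiliev invariant of type $m$ of pure virtual braids comes from $gl(m+1)$, whatever the number of strands. This rank is optimal up to a factor of two. We also show that quantum $gl(2)$, which suffices for classical braids, does not separate virtual braids.
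\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The result}
The pure virtual braid group $vP_n$ \cite{Ka,Ba} has generators $\sigma_{ij}$, $1\le i\ne j\le n$ (strand $i$ crosses positively over strand $j$), and relations
\[
\sigma_{ij}\sigma_{ik}\sigma_{jk}=\sigma_{jk}\sigma_{ik}\sigma_{ij},\qquad
\sigma_{ij}\sigma_{kl}=\sigma_{kl}\sigma_{ij}\qquad(i,j,k,l\text{ distinct}).
\]
The universal $R$-matrix of $U_\hbar(gl(N))$ satisfies these relations, so $\sigma_{ij}\mapsto R_{ij}$ defines a multiplicative invariant $J_N$ with values in $U_\hbar(gl(N))^{\otimes n}$. Let $V$ be the defining representation. For $\kappa=(\kappa_1,\dots,\kappa_n)$, let $J_{N,\kappa}$ be the action of $J_N$ on $(V^{\otimes\kappa_1}\otimes\dots\otimes V^{\otimes\kappa_n})[[\hbar]]$. On the subgroup of classical pure braids these are the Reshetikhin--Turaev invariants, and the main theorem of Bar-Natan \cite{BN} says that they separate that subgroup. We extend it to the whole group.

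\begin{theorem}\label{main}
The invariants $J_{N,\kappa}$, taken for all $N$ and $\kappa$, separate pure virtual braids.
\end{theorem}

Virtual braids that are not pure are treated in remark~\ref{nonpure}. Theorem~\ref{main} rests on the following statement, whose terms are recalled in section~\ref{vass}.

\begin{theorem}\label{span}
Let $N\ge m+1$. Every rational Vassiliev invariant of type $m$ on $vP_n$ is a linear combination of the coefficients of $\hbar^0,\dots,\hbar^m$ in the matrix entries of the $J_{N,\kappa}$ with $0\le\kappa_i\le m$.
\end{theorem}

For classical braids, it has been learned since \cite{BN} that fewer invariants suffice. The Lawrence--Krammer representation is faithful \cite{Bi,Kr}, and cabled Jones representations separate braids \cite[theorem 5.1]{FWW}, so one may take $N=2$. Virtual braids behave differently.

\begin{theorem}\label{limits}
\begin{enumerate}
\item Write $(u,v)=uvu^{-1}v^{-1}$. The element $((\sigma_{51},\sigma_{52}),(\sigma_{53},\sigma_{54}))$ of $vP_5$ is nontrivial, and its invariant $J_2$ is $1$.
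\item For $n\ge3$, no finite set of the invariants $J_{N,\kappa}$ separates $vP_n$.
\item If $N\le m/2$ and $n>m$, the conclusion of theorem~\ref{span} is false, even if all $\kappa$ are allowed.
\end{enumerate}
\end{theorem}

We do not decide whether a single $N\ge3$, with all $\kappa$, suffices in theorem~\ref{main}. Nor do we determine the least $N$ in theorem~\ref{span} exactly.

\subsection{Vassiliev invariants}\label{vass}
We work over $\Q$. Let $I$ be the augmentation ideal of $\Q[vP_n]$. It is generated by the semi-virtual crossings $\sigma_{ij}^{\pm1}-1$ of \cite{GPV}. A function on $vP_n$ is a \emph{Vassiliev invariant of type $m$} if its linear extension vanishes on $I^{m+1}$.

Chord diagrams are replaced by arrow diagrams. Let $\fp_n$ be the graded Lie algebra generated in degree $1$ by \emph{arrows} $a_{ij}$ ($i\ne j$; the tail is $i$ and the head is $j$), with relations
\begin{equation}\label{6T}
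[a_{ij},a_{ik}]+[a_{ij},a_{jk}]+[a_{ik},a_{jk}]=0,\qquad[a_{ij},a_{kl}]=0\qquad(i,j,k,l\text{ distinct}).
\end{equation}
Put $\A_n=U(\fp_n)$. We normalize $\hbar$ so that $R=1+\hbar r+O(\hbar^2)$, where
\[
r=\sum_{p<q}e_{pq}\otimes e_{qp}+\frac12\sum_pe_{pp}\otimes e_{pp}.
\]
Then $a_{ij}\mapsto r_{ij}$ defines an algebra map $W_N:\A_n\to U(gl(N))^{\otimes n}$. Taking lowest order terms in the relations of $vP_n$, and in products of the $R_{ij}-1$, gives the following standard fact.

\begin{fact}\label{weights}
{\rm(See \cite{BEER}.)} The rule $a_{ij}\mapsto\sigma_{ij}-1$ defines a surjection $\A_n\to\bigoplus_mI^m/I^{m+1}$. So an invariant of type $m$ gives a functional on the degree $m$ part of $\A_n$, its \emph{weight system}, which determines it up to invariants of lower type. The coefficient of $\hbar^m$ in $J_{N,\kappa}$ is of type $m$. Its weight system is $W_N$, acting on $\bigotimes_iV^{\otimes\kappa_i}$.
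\end{fact}

\subsection{Sketch of the proof}
In section~\ref{gl} we show that $W_N$ is injective in degree $m$ when $N>m$, which gives theorem~\ref{span}. We first treat diagrams whose arrows form a forest, by comparing a spanning set with a set of the same size that $gl(N)$ proves to be independent. Cabling then turns any diagram into a forest. In section~\ref{sep} we show that Vassiliev invariants separate $vP_n$, and theorem~\ref{main} follows. Section~\ref{cors} contains some corollaries and the proof of theorem~\ref{limits}.

\begin{remark}
This plan, including the use of cablings and of a triangular pairing, follows \cite{BN}. There both halves depend on combing, that is, on the decomposition of the classical group and of its algebra of chord diagrams into free pieces. We use proposition~\ref{free} instead, in both halves. The statement of section~\ref{sep} is equivalent to $vP_n$ being residually torsion-free nilpotent. This is proved for $n\le3$ in \cite{BMVW} and listed as open for $n\ge4$ in \cite{SW}, so we include a full proof.
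\end{remark}

\subsection{Acknowledgement of earlier work}
Weight systems on arrow diagrams were studied by Haviv \cite{Ha} and Leung \cite{Leu}. The ordering of tails before heads is Enriquez's \cite{En}. Our spanning set is related to the Gr\"obner bases of \cite{BEER,Lee}. Proposition~\ref{free} adapts the Magnus embedding and Fox's derivatives. The action in section~\ref{action} is the solution of the Yang--Baxter equation due to Weinstein and Xu \cite{WX} and to Lu, Yan and Zhu \cite{LYZ}. We also rely on Chterental's classification of virtual braids \cite{Ch}, in the form given by Bar-Natan, Dancso and van der Veen \cite{BDV}.

\section{All Vassiliev invariants of pure virtual braids come from $gl(N)$}\label{gl}

\subsection{Symbols}
Filter $U(gl(N))^{\otimes n}$ by total Poincar\'e--Birkhoff--Witt (PBW) degree. The associated graded algebra consists of the polynomials in the entries $z_i^{pq}$ of $n$ matrices $z_i$. An element $X\in gl(N)$ in the $i$th factor has symbol $\tr(Xz_i)$.

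\begin{definition}
A \emph{cyclic polynomial} of length $d\ge2$ is a family of polynomials, one for each $N$, of the form
\[
\sum\varphi(i_1,\dots,i_d;p_1,\dots,p_d)\,z_{i_1}^{p_1p_2}z_{i_2}^{p_2p_3}\cdots z_{i_d}^{p_dp_1}.
\]
Here $\varphi$ is independent of $N$, and depends on the \emph{labels} $p_1,\dots,p_d$ only through the equalities and inequalities among them. A \emph{cycle} is a monomial of this shape with distinct labels. Cyclic polynomials are \emph{independent on cycles} if every nontrivial linear combination of them contains a cycle with nonzero coefficient.
\end{definition}

If $\ell\in\fp_n$ has degree $m$, then $W_N(\ell)$ has filtration at most $m+1$. Let $H(\ell)$ be its symbol in degree $m+1$. This is a cyclic polynomial. Indeed, $H(a_{ij})$ is one, $H$ takes brackets to Poisson brackets, and the Poisson bracket splices two closed walks into one by identifying a label of each.

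\begin{lemma}\label{bouquet}
Let $H_1,H_2,\dots$ be cyclic polynomials of lengths $m_1+1,m_2+1,\dots$ that are independent on cycles. Let $\Phi(X_1,X_2,\dots)$ be a nonzero polynomial, homogeneous of degree $k$, and homogeneous of weight $m$ when $X_\alpha$ has weight $m_\alpha$. Then $\Phi(H_1,H_2,\dots)\ne0$ for every $N\ge m+1$.
\end{lemma}

\begin{proof}
Let $E$ be the span of the $H_\alpha$ that occur, and regard $\Phi$ as an element of $S^kE$. The functionals $\langle c,\cdot\rangle$, `coefficient of the cycle $c$', span $E^*$. Hence there are cycles $c_1,\dots,c_k$ such that the functional
\begin{equation}\label{perm}
X_{\alpha_1}\cdots X_{\alpha_k}\longmapsto\sum_{\pi\in S_k}\prod_s\langle c_{\pi(s)},H_{\alpha_s}\rangle
\end{equation}
is nonzero on $\Phi$. Their lengths add up to $m+k$. Relabel each $c_s$, preserving order, so that all have least label $1$ and no other label is shared. This uses $m+1$ labels and does not change \eqref{perm}.

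A closed walk dividing the monomial $c_1\cdots c_k$ is a product of some of the $c_s$. So if $k$ nonempty closed walks have product $c_1\cdots c_k$, they are the $c_s$ in some order. Thus \eqref{perm} computes the coefficient of $c_1\cdots c_k$ in $\Phi(H_1,H_2,\dots)$.
\end{proof}

\subsection{Triangular matrices}\label{models}
A \emph{model} is a finite set $P$ with two total orders, $<$ and $\prec$. Let $\fm$ be the Lie algebra spanned by the matrices $e_{pq}$ with $p\prec q$. It is the direct sum of the subalgebras $\fm_+$ and $\fm_-$, spanned by those $e_{pq}\in\fm$ with $p<q$ and with $p>q$ respectively. Write $u=u_++u_-$ accordingly.

Consider the expressions built from $x_1,\dots,x_n,y_1,\dots,y_n$ using linear combinations, brackets and $u\mapsto u_\pm$. An \emph{evaluation} is a model together with values $x_i\in\fm_+$ and $y_i\in\fm_-$. Let $L$ be the space of expressions modulo those that vanish in every evaluation. It is a graded Lie algebra, with $x_i,y_i$ of degree $1$, and is the direct sum of subalgebras $L_+$ and $L_-$. Let $X$ be the span of the $x_i$ and $Y$ the span of the $y_i$.

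\begin{proposition}\label{free}
\begin{enumerate}
\item There are linear maps $\partial_i:L\to U(L)$ with
\[
\partial_i[u,v]=u\,\partial_iv-v\,\partial_iu,\qquad\partial_iL_-=0,\qquad\partial_ix_j=\delta_{ij}.
\]
\item The map $u\otimes x_i\mapsto(\ad_ux_i)_+$ embeds the free Lie algebra on $U(L_-)\otimes X$ in $L_+$.
\end{enumerate}
The same holds after exchanging $+$ with $-$ and $x$ with $y$.
\end{proposition}

\begin{proof}
Each evaluation makes $\Q^P$ a $U(L)$-module. We claim that these modules are jointly faithful. They are closed under tensor products: give $P\times P'$ the two lexicographic orders, and note that $(u,u')\mapsto u\otimes1+1\otimes u'$ preserves brackets and projections. Their common annihilator is graded, as one sees by scaling the $x_i$ and $y_i$.

Suppose $u\ne0$ is a homogeneous element of least degree in the annihilator. That degree is positive. The coproduct of $u$, minus $u\otimes1+1\otimes u$, kills all tensor products and involves only factors of lower degree. So it is zero. Thus $u$ is primitive, $u\in L$, and $u=0$ by the definition of $L$. This proves the claim.

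(1) Define $\partial_i$ on expressions by the bracket rule above and by $\partial_ix_j=\delta_{ij}$, $\partial_iy_j=0$, $\partial_i(u_+)=\partial_iu$, $\partial_i(u_-)=0$. Given an evaluation, add to $P$ an element that is largest in both orders. The new Lie algebra is $\fm\ltimes\Q^P$, and $\Q^P$ lies in its $+$ part. Replace $x_i$ by $x_i+v$, with $v\in\Q^P$. An expression $u$ now has the value $u+(\partial_iu)v$. If $u$ vanishes in all evaluations, the claim gives $\partial_iu=0$. So $\partial_i$ descends to $L$.

(2) Let $F$ be the free Lie algebra in question, and denote images in $U(L_+)$ by a bar. Let $u$ run over a homogeneous basis of $U(L_-)$. By (1), $\partial_i(\ad_ux_j)_+=\delta_{ij}u$. Suppose $f\in F$ is a nonzero homogeneous element of least degree with $\bar f=0$. In the free associative algebra $U(F)$, write $f=\sum f_{u,i}\cdot(u\otimes x_i)$. Then
\[
0=\partial_i\bar f=\sum_u\bar f_{u,i}\,u\qquad\text{in }U(L)=U(L_+)\otimes U(L_-),
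\]
so all $\bar f_{u,i}$ vanish. By minimality and PBW, $U(F)\to U(L_+)$ is injective below the degree of $f$. Hence all $f_{u,i}$ vanish, a contradiction.

Reversing $<$ exchanges $+$ and $-$.
\end{proof}

\subsection{Trees}
For each finite set fix a basis of the multilinear Lie polynomials in its elements, and call its members \emph{basic}. A \emph{Lie tree} $\tau$ is an oriented tree whose vertices are at least two of the indices $1,\dots,n$, in which every vertex is a source or a sink and carries a basic Lie polynomial in its edges. Put $r$ on each edge, with the first leg at the source. Evaluate the Lie polynomial at each vertex $i$ and pair it with $z_i$ by the trace. This gives a polynomial $H(\tau)$.

\begin{proposition}\label{trees}
The $H(\tau)$ are cyclic polynomials, and they are independent on cycles.
\end{proposition}

\begin{proof}
Since $H(\tau)$ is multilinear in the $z_i$ belonging to its vertices, we may fix the vertex set $T$ and a root $o\in T$. Let $i\ne o$ be a vertex with Lie polynomial $\lambda(Z,Z_1,\dots,Z_d)$, where $Z$ is the edge towards the root. By invariance of the trace,
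\[
\tr\bigl(z_i\,\lambda(Z,Z_1,\dots,Z_d)\bigr)=\tr(Z\,\ad_uz_i),
\]
where $\lambda\mapsto u$ is a linear bijection onto the multilinear associative polynomials in $Z_1,\dots,Z_d$.

Now contract the copies of $r$, starting at the leaves. A sink $i$ passes to its parent the upper triangular part of $\ad_uz_i$, and a source passes the lower triangular part, in both cases with the diagonal halved. Here $u$ is evaluated on the matrices that $i$ has received. Finally $H(\tau)=\tr(z_ov_\tau)$, where $v_\tau$ is the Lie polynomial of the root, evaluated on the matrices it receives. This formula shows that $H(\tau)$ is cyclic.

Take an evaluation, identify $(P,<)$ with $\{1,\dots,N\}$, and put $z_i=x_i+y_i$ for $i\ne o$. All diagonals then vanish. A sink receives elements of $\fm_-$ and passes $(\ad_ux_i)_+$. A source receives elements of $\fm_+$ and passes $(\ad_uy_i)_-$. So $v_\tau$ is given by an element of $L$.

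Define $F_+$ and $F_-$, degree by degree, as the free Lie algebras on $U(F_-)\otimes X$ and $U(F_+)\otimes Y$. By proposition~\ref{free}(2) and induction on the degree, $F_\pm$ embeds in $L_\pm$. By construction the $v_\tau$ form a basis of the part of $F_+\oplus F_-$ in which each index of $T\setminus\{o\}$ occurs once and no other index occurs. Hence they are independent in $L$.

So a nontrivial combination of the $H(\tau)$ is nonzero at some point with $z_i\in\fm$ for $i\neq o$ and with $z_o$ arbitrary. One of its monomials is nonzero at that point. Read from the factor after $z_o$, its labels increase strictly for $\prec$. It is therefore a cycle.
\end{proof}

\subsection{Forests}
For $i<j$ put $t_{ij}=a_{ij}+a_{ji}$. We call the $a_{ij}$ and $t_{ij}$ with $i<j$ \emph{letters}; they generate $\A_n$. The symbols $u_{ij},v_{ij},w_{ij}$ stand for either letter with indices $i<j$.

\begin{definition}
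Letters $u_{ij}$ and $v_{kl}$ with $j<l$ are \emph{exchangeable} unless $v_{kl}=a_{jl}$. Letters with the same second index are not exchangeable. Two words are \emph{equivalent} if they are related by swaps of adjacent exchangeable letters. Fix an order on the letters. A word is \emph{normal} if it is lexicographically least in its class. The \emph{height} of a word is the sum of all its indices.
\end{definition}

Letters with disjoint indices commute in $\A_n$. For the other exchangeable pairs, the six relations \eqref{6T} on three indices $i<j<k$ give
\begin{equation}\label{rewrite}
[u_{ij},v_{ik}]\in\operatorname{span}\bigl\{[u'_{ij},w_{jk}],\,[v'_{ik},w_{jk}]\bigr\},\qquad
[u_{ij},t_{jk}]=-[u_{ik},t_{jk}].
\end{equation}
For the first formula, each relation has exactly one term with no arrow between $j$ and $k$, and all four such terms occur. For the second, add the relations for $(i,j,k)$ and $(i,k,j)$, and those for $(j,k,i)$ and $(k,j,i)$. Consequently:

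\begin{enumerate}
\item[$(*)$] A swap changes a word, in $\A_n$, by a combination of other words. The multiset of indices of each of these is obtained by replacing one occurrence of the smaller index of a swapped letter by its larger index.
\end{enumerate}

These error terms have greater height. So the normal words span $\A_n$.

A word in arrows or letters defines a multigraph on $\{1,\dots,n\}$. It is a \emph{forest word} if this graph has no circuit, a double edge counting as a circuit. The relations \eqref{6T} preserve the number of edges and the partition into connected components. Hence $\A_n$ is the direct sum of the span $\A_n^f$ of the forest words and the span of the other words. The Lie algebra $\fp_n$ splits in the same way.

\begin{fact}\label{CF}
{\rm(Cartier and Foata \cite{CF}.)} In a monoid defined by letting some pairs of generators commute, the formal sum of all elements is the inverse of $\sum_C(-1)^{|C|}\prod_{c\in C}c$. Here $C$ runs over the sets of pairwise commuting generators.
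\end{fact}

\begin{proposition}\label{forests}
The normal forest words are a basis of $\A_n^f$. If $\ell\in\fp_n\cap\A_n^f$ is nonzero of degree $m$, then $H(\ell)$ contains a cycle involving $m+1$ different matrices $z_i$.
\end{proposition}

\begin{proof}
Let $M$ be the monoid of words in letters modulo equivalence. Let $M'$ be the monoid generated by all arrows, in which two arrows commute when they have different tails and different heads. We claim that $M$ and $M'$ have the same number $f$ of classes of forest words.

Consider the commutative ring with basis the partitions of $\{1,\dots,n\}$, where the product of two partitions is their join if ranks add and is zero otherwise. (The rank is $n$ minus the number of blocks.) Send each generator to the partition that joins its two indices. A forest word goes to its partition, and any other word goes to $0$. By fact~\ref{CF} it suffices to count, in both monoids, the commuting sets that form a spanning tree of a given set of $b$ indices.

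In $M'$ these are the directed paths, and there are $b!$ of them. In $M$ each index but the least is joined to exactly one smaller index, and the letter must be a $t$ unless that smaller index is the least. This gives $2\cdot3\cdots b=b!$ sets as well. The claim follows, and $\dim\A_n^f\le f$.

A forest class in $M'$ is an oriented forest with, at each vertex, an order on the outgoing edges and an order on the incoming edges. In a forest, any choice of linear orders on the edges at each vertex is induced by a linear order on all edges. Putting outgoing edges before incoming ones at each vertex, we thus get $f$ elements of $\A_n^f$.

Now change basis at each vertex by PBW. Replace the words in the outgoing edges by ordered products of basic Lie polynomials, one for each block of a partition of these edges, and do the same for the incoming edges. Splitting each vertex into its blocks cuts the forest into Lie trees $\tau_1,\dots,\tau_k$. We obtain $f$ elements of $\A_n^f$, indexed by distinct sets of Lie trees. If such an element has degree $m$, its image under $W_N$ has filtration at most $m+k$, with symbol $H(\tau_1)\cdots H(\tau_k)$.

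Take a nontrivial combination of these elements in degree $m$, and let $k$ be the largest number of trees that occurs. By proposition~\ref{trees} and lemma~\ref{bouquet}, its image has filtration exactly $m+k$ when $N>m$. So the $f$ elements are independent, and both they and the normal forest words are bases. If the combination is $\ell$, the filtration is at most $m+1$, so $k=1$. Then $H(\ell)$ is a nontrivial combination of the $H(\tau)$, and proposition~\ref{trees} applies.
\end{proof}

\subsection{Cabling}
Fix $m\ge1$, and let $\pi:\{1,\dots,2mn\}\to\{1,\dots,n\}$ be the non-decreasing map with fibers of size $2m$. Cabling is the algebra map
\[
\Delta:\A_n\to\A_{2mn},\qquad\Delta(a_{ij})=\sum_{\pi(i')=i,\ \pi(j')=j}a_{i'j'}.
\]
It sends a word in letters to the sum of all its \emph{lifts}, obtained by replacing each occurrence of an index by a preimage under $\pi$.

\begin{proposition}\label{cable}
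If $w$ is a nontrivial combination of normal words of length $m$, the component of $\Delta w$ in $\A^f_{2mn}$ is nonzero. In particular, the normal words are a basis of $\A_n$.
\end{proposition}

\begin{proof}
Among the words of least height in $w$, let $u=u_1\cdots u_m$ be lexicographically greatest. For each position $s$, let $b(s)$ be the last earlier position, if there is one, whose letter is not exchangeable with $u_s$.

We build a lift $\tilde u$ from left to right. Suppose $b(s)$ exists. Then either $u_s$ and $u_{b(s)}$ have the same second index $j$, or they are $v_{ij}$ and $a_{jk}$ in some order. Lift this occurrence of $j$ in $u_s$ as it was lifted in $u_{b(s)}$. Lift every other occurrence of an index to a value not used before. Then $\tilde u$ is a forest word, and its letters in positions $b(s)$ and $s$ are not exchangeable.

Define the \emph{$\pi$-height} of a word as the sum of the images of its indices under $\pi$. By $(*)$, error terms never have smaller $\pi$-height. In a lift the two indices of each letter have different images, so the error terms of its swaps have strictly greater $\pi$-height. Hence a lift of a word $v$ equals the normal word of its class, plus normal words whose $\pi$-height exceeds the height of $v$.

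Expand the forest component of $\Delta w$ in the basis of proposition~\ref{forests}. By the previous paragraph and the choice of $u$, only lifts equivalent to $\tilde u$ contribute to the coefficient of the normal word of the class of $\tilde u$. Let $\tilde v$ be such a lift, of a word $v$ occurring in $w$. Then $v$ has the same height as $u$, and $\tilde v$ is a rearrangement of $\tilde u$ in which letter $b(s)$ precedes letter $s$.

Suppose that $\tilde v\ne\tilde u$. Let $d$ be the first position where they differ, and let it hold letter number $s>d$ of $\tilde u$. Then $b(s)$ is undefined or less than $d$, so $u_s$ is exchangeable with $u_d,\dots,u_{s-1}$. As $u$ is normal, $u_s>u_d$. So $v>u$, contrary to the choice of $u$. Thus $\tilde v=\tilde u$, and the coefficient in question is the coefficient of $u$ in $w$.
\end{proof}

\subsection{The conclusion of the proof}

\begin{proposition}\label{inj}
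If $N\ge m+1$, then $W_N$ is injective on the degree $m$ part of $\A_n$.
\end{proposition}

\begin{proof}
Let $\ell\in\fp_n$ be nonzero of degree $d$, and cable it. Write $\Delta\ell=\ell'+\ell''$, with $\ell'$ the forest component. By propositions~\ref{cable} and~\ref{forests}, $H(\ell')$ contains a cycle involving $d+1$ different matrices. The element $\ell''$ is a combination of iterated brackets whose edges form a connected graph with $d$ edges and a circuit. So each monomial of $H(\ell'')$ involves at most $d$ matrices, and $H(\Delta\ell)$ contains a cycle.

Under $W_N$, cabling becomes the iterated coproduct. So $H(\Delta\ell)$ is obtained from $H(\ell)$ by the substitution $z_i\mapsto\sum_{\pi(i')=i}z_{i'}$, and $H(\ell)$ contains a cycle too. It follows that for a homogeneous basis $\ell_1,\ell_2,\dots$ of $\fp_n$, the $H(\ell_\alpha)$ are independent on cycles.

Expand a nonzero $w\in\A_n$ of degree $m$ in ordered monomials in the $\ell_\alpha$. Let $k$ be the largest number of factors that occurs, and let $\Phi$ be the polynomial formed by the terms with $k$ factors. Then $W_N(w)$ has filtration at most $m+k$, with symbol $\Phi(H(\ell_1),H(\ell_2),\dots)$. This is nonzero by lemma~\ref{bouquet}.
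\end{proof}

\begin{proof}[Proof of theorem~\ref{span}]
The part of $U(gl(N))$ of filtration at most $m$ acts faithfully on $\bigoplus_{k\le m}V^{\otimes k}$. Indeed, let $\rho$ be the action on $V$ and $\epsilon$ the counit, and let $u$ have filtration exactly $k$. Applying $(\rho-\epsilon)^{\otimes k}$ to the iterated coproduct of $u$ gives its symmetrized symbol, which is nonzero. So $u$ cannot kill all of $V^{\otimes0},\dots,V^{\otimes k}$.

In degree $m$, each tensor factor of $W_N$ has filtration at most $m$. By proposition~\ref{inj}, the matrix entries of $W_N$ with $\kappa_i\le m$ therefore span the functionals on the degree $m$ part of $\A_n$. Fact~\ref{weights} and induction on the type finish the proof.
\end{proof}

\section{Vassiliev invariants separate pure virtual braids}\label{sep}

\begin{proposition}\label{separate}
If every Vassiliev invariant has the same value on $\beta\in vP_n$ as on $1$, then $\beta=1$.
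\end{proposition}

Since the $J_{N,\kappa}$ are multiplicative, this proposition and theorem~\ref{span} imply theorem~\ref{main}.

\subsection{An action of $vP_n$}\label{action}
Let $\hat L$ be the degree completion of the Lie algebra $L$ of section~\ref{models}. Put $G=\exp\hat L$ and $G_\pm=\exp\hat L_\pm$, inside the completion of $U(L)$. By successive approximation, every element of $G$ factors uniquely in $G_+G_-$, and also in $G_-G_+$.

A \emph{square} is a relation $hg=g'h'$ with $g,g'\in G_+$ and $h,h'\in G_-$. By unique factorization, a square is determined by either of $g,g'$ together with either of $h,h'$. Writing $g'=h\lact g$ and $h'=h\ract g$ defines a left action of $G_-$ on the set $G_+$ and a right action of $G_+$ on the set $G_-$.

A \emph{frame} is a tuple $(g_i,h_i)\in(G_+\times G_-)^n$ with $\log g_i\equiv x_i$ and $\log h_i\equiv y_i$ modulo degrees $\ge2$. The \emph{standard frame} is $(e^{x_i},e^{y_i})$. By the definition of $L$, the substitution $x_i\mapsto\log g_i$, $y_i\mapsto\log h_i$ is well defined on $\hat L$. It preserves $\hat L_\pm$ and is the identity on the associated graded, so it is an automorphism. It carries the standard frame to the given one.

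\begin{lemma}\label{letters}
For every frame, the elements $h\lact g_i$ are distinct for distinct pairs $(h,i)$, and they freely generate a free subgroup of $G_+$. The same holds for the elements $h_i\ract g$ of $G_-$.
\end{lemma}

\begin{proof}
We may assume that the frame is standard. Extend $\partial_j$ to the completion of $U(L)$ by $\partial_j(uv)=u\,\partial_jv+\epsilon(v)\partial_ju$, with $\epsilon$ the counit. For $g\in G$ put $D_jg=(\partial_jg)\cdot x_j/(e^{x_j}-1)$. Then
\[
D_j(gg')=D_jg+gD_jg',\qquad D_jG_-=0,\qquad D_j(h\lact e^{x_i})=\delta_{ij}h.
\]
The last formula shows that the elements $h\lact e^{x_i}$ are distinct.

Suppose $\gamma_1^{\eps_1}\cdots\gamma_k^{\eps_k}=1$ is a shortest nonempty reduced relation among them, with $\gamma_s=\eta_s\lact e^{x_{i_s}}$ and $\eps_s=\pm1$. Let $\xi_s\in G_+$ be the product of the first $s-1$ factors if $\eps_s=1$, and of the first $s$ factors if $\eps_s=-1$. Applying $D_j$ gives $\sum_{i_s=j}\eps_s\xi_s\eta_s=0$. Distinct group-like elements are linearly independent. So there are $s<t$ with $i_s=i_t$, $\eps_s=-\eps_t$ and $\xi_s\eta_s=\xi_t\eta_t$.

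By unique factorization $\xi_s=\xi_t$ and $\gamma_s=\gamma_t$. Hence the subword strictly between positions $s$ and $t$ has product $1$. By minimality it is empty, so the relation was not reduced.

The second statement follows by inverting the squares and exchanging $+$ and $-$.
\end{proof}

Let $\sigma_{ij}$ act on frames from the right, by replacing the entries with indices $i$ and $j$ by the barred entries defined by
\begin{equation}\label{act}
h_jg_i=\bar g_i\bar h_j,\qquad g_jg_i=\bar g_i\bar g_j,\qquad h_jh_i=\bar h_i\bar h_j.
\end{equation}
This map is invertible. To check the relations of $vP_n$, let $(f_1,f_2,f_3)$ be any of
\[
(g_1,g_2,g_3),\quad(g_1,g_2,h_3),\quad(g_1,h_2,h_3),\quad(h_1,h_2,h_3).
\]
Both $\sigma_{12}\sigma_{13}\sigma_{23}$ and $\sigma_{23}\sigma_{13}\sigma_{12}$ produce entries satisfying $f_3f_2f_1=\bar f_1\bar f_2\bar f_3$. By unique factorization these four equations determine all six barred entries. So $vP_n$ acts.

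Let $\phi_\beta$ be the automorphism of $\hat L$ that carries the standard frame to its image under $\beta$. Such automorphisms commute with \eqref{act}, so $\beta\mapsto\phi_\beta$ is a homomorphism. Since $\phi_\beta-1$ raises degree, the degree $m+1$ parts of $\phi_\beta(x_i)$ and $\phi_\beta(y_i)$ are Vassiliev invariants of type $m$. To prove proposition~\ref{separate} it therefore suffices to show that only $\beta=1$ fixes the standard frame.

\subsection{Over-then-under diagrams}
An \emph{OU diagram} consists of $n$ oriented strands and finitely many signed crossings. Strand $i$ is a part $O_i$ followed by a part $U_i$. Each crossing occupies one point of some $O_i$, where it is over, and one point of some $U_j$, where it is under. No planarity is required. The crossings cut the parts into \emph{segments}.

An \emph{R1 deletion} removes a crossing that is last on some $O_i$ and first on $U_i$. An \emph{R2 deletion} removes two crossings of opposite signs that are adjacent both on an $O$ part and on a $U$ part.

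Let $D$ be an OU diagram in which $U_i$ has the crossings $c_1,\dots,c_k$, in this order, with signs $\eps_1,\dots,\eps_k$. Append $\sigma_{ij}^\eps$ to $D$, and pull strand $j$ back underneath $U_i$ until it crosses $O_i$. This is the \emph{glide} of \cite{BDV}. It gives an OU diagram $D\cdot\sigma_{ij}^\eps$ in which $U_j$ is prolonged by crossings
\[
d_k,\dots,d_1,\ d_0,\ e_1,\dots,e_k.
\]
The crossing $d_0$ has sign $\eps$ and is last on $O_i$. For $s\ge1$, the crossings $d_s$ and $e_s$ have signs $-\eps_s$ and $\eps_s$, and are the two neighbours of $c_s$ on its $O$ part. The order there is $e_s,c_s,d_s$ if $\eps\eps_s=1$, and $d_s,c_s,e_s$ otherwise.

\begin{fact}\label{Cht}
{\rm(Chterental \cite{Ch}; in this form, \cite[theorem 4.1, with 3.3 and 3.6]{BDV}.)} The OU diagram obtained from a pure virtual braid by glides, taken modulo R1 and R2 moves, is a complete invariant. In particular, start from the diagram without crossings, and apply the generators in a word for $\beta$ in turn, with any R1 and R2 deletions between and after these steps. If no crossing remains, then $\beta=1$.
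\end{fact}

\subsection{Colorings}
Color the segments of the $O$ parts by elements of $G_+$, and those of the $U$ parts by elements of $G_-$. At a positive crossing $c$, let $g(c),h(c)$ be the incoming colors and $g'(c),h'(c)$ the outgoing ones. At a negative crossing, let the primed colors be the incoming ones and the unprimed colors the outgoing ones. We speak accordingly of the primed and unprimed sides of $c$. We require a square
\[
h(c)g(c)=g'(c)h'(c)
\]
at every crossing. Let $o_j$ be the last color on $O_j$, and form the products along $U_j$
\[
w_j=\prod g(c)^{\eps(c)},\qquad w'_j=\prod g'(c)^{\eps(c)},
\]
where $\eps(c)$ is the sign of $c$. The colored diagram \emph{represents} the frame $(g_j,h_j)$ if, for each $j$, the first color on $O_j$ is $e^{x_j}$, the last color on $U_j$ is $h_j$, and
\begin{equation}\label{rep}
g_j=(w'_j)^{-1}o_jw_j.
\end{equation}

Passing through $c$ acts on the $O$ color by $h(c)^{\eps(c)}\lact{}$ and on the $U$ color by ${}\ract g(c)^{\eps(c)}$. So the $O$ colors are among the free generators of lemma~\ref{letters} for the standard frame, and the $U$ colors are among those for the frame represented. We regard $w_j$ and $w'_j$ as words in free generators. The colored diagram is \emph{reduced} if all $w_j$ are reduced words.

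If crossings $c,d$ of opposite signs are adjacent on $U_j$, then $h(c)=h(d)$ or $h'(c)=h'(d)$. Each of the conditions $g(c)=g(d)$ and $g'(c)=g'(d)$ then says that the two squares coincide. Hence a subword of $w_j$ is reduced if and only if the corresponding subword of $w'_j$ is.

\begin{lemma}\label{distinct}
In a reduced colored diagram representing a frame, different $O$ segments have different colors.
\end{lemma}

\begin{proof}
The colors of two segments of $U_j$ differ by the action of a nonempty subword of $w_j$. By both halves of lemma~\ref{letters}, all $U$ segments therefore have different colors.

Suppose that $c,d$ are adjacent on an $O$ part, have opposite signs, and satisfy $h(c)=h(d)$. They also satisfy $g(c)=g(d)$ or $g'(c)=g'(d)$, so their squares coincide. As $U$ colors are distinct, $c$ and $d$ are the ends of one $U$ segment. They then cancel in some $w_j$, which is impossible. So the word in the $h(c)^{\eps(c)}$ along each $O$ part is reduced, and lemma~\ref{letters} gives the claim.
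\end{proof}

\begin{lemma}\label{step}
Suppose $D$ has a reduced coloring representing a frame $F$. After some R2 deletions, $D\cdot\sigma_{ij}^\eps$ has a reduced coloring representing $F\cdot\sigma_{ij}^\eps$.
\end{lemma}

\begin{proof}
Reversing all signs and replacing $G$ by its opposite group preserves squares, equation \eqref{rep}, reducedness and glides, and turns \eqref{act} into its inverse. So we may assume $\eps=1$.

Call an $O$ segment of $D\cdot\sigma_{ij}$ \emph{new} if it is adjacent to some $c_s$ or follows $d_0$. The other $O$ segments correspond bijectively to those of $D$, and keep their colors. The $U$ segments of $D$ outside $U_i$ also keep their colors.

The unprimed $O$ sides of the added crossings are old segments, and they append to $w_j$ the word $(w'_i)^{-1}o_iw_i=g_i$. Each new $O$ segment is the primed side of exactly one added crossing. Starting from $h_j$, the squares at the added crossings therefore determine in turn the remaining colors on $U_j$ and the colors of the new $O$ segments. Multiplying these squares and comparing with \eqref{act}, we find that the last color on $U_j$ is $\bar h_j$, and that the word appended to $w'_j$ has product $\bar g_i$. That word is also the new right side of \eqref{rep} for strand $i$. For strand $j$ the new right side is $\bar g_i^{-1}g_jg_i=\bar g_j$.

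It remains to recolor $U_i$. Let $b_0,\dots,b_k$ be its old colors, in order. On $U_j$, let $p_s$ be the color just before $d_s$, and $q_s$ the color just after $e_s$, where $e_0=d_0$. Replace $b_s$ by $p_sb_sq_s^{-1}$. The last color becomes $h_jh_i\bar h_j^{-1}=\bar h_i$.

To check the square at $c_s$, let $\gamma,\gamma'$ be the old values of $g(c_s)^{\eps_s},g'(c_s)^{\eps_s}$, and let $\delta,\delta'$ be the new ones. The old square at $c_s$ and the squares at $d_s$ and $e_s$ read
\[
b_{s-1}\gamma=\gamma'b_s,\qquad p_{s-1}\gamma'=\delta'p_s,\qquad q_{s-1}\gamma=\delta q_s.
\]
They give $(p_{s-1}b_{s-1}q_{s-1}^{-1})\,\delta=\delta'\,(p_sb_sq_s^{-1})$, as required. So we have a coloring that represents $F\cdot\sigma_{ij}$.

The words $w_l$ with $l\ne i,j$ are unchanged. The new $w_i$ is the primed word of $e_1,\dots,e_k$, whose unprimed word is the old $w_i$, so it is reduced. Finally, by lemma~\ref{distinct} for $D$, crossings $c,d$ on $U_j$ with $g(c)=g(d)$ have the same unprimed $O$ segment. So if $c$ and $d$ cancel in $w_j$, they admit an R2 deletion. Their squares coincide, so the outer segments that merge have equal colors. The deletion shortens $w_j$. It preserves the other words $w_l$, the frame represented, and the property of $U_j$ just stated. Repeat until $w_j$ is reduced.
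\end{proof}

\begin{proof}[Proof of proposition~\ref{separate}]
Suppose $\beta$ fixes the standard frame. Apply lemma~\ref{step} along a word for $\beta$, starting from the diagram without crossings. We reach a diagram whose $O$ colors are distinct, whose words $w_j,w'_j$ are reduced, and in which
\[
e^{x_j}=(w'_j)^{-1}o_jw_j\qquad\text{for all }j.
\]
Suppose $U_j$ has crossings, and let $c$ be the first. The right side has length at least three, so $o_j$ must cancel with a neighbour. Either $c$ is positive and $g'(c)=o_j$, or $c$ is negative and $g(c)=o_j$. In both cases the outgoing $O$ segment of $c$ has color $o_j$, so it is the last segment of $O_j$.

Remove $c$ by an R1 deletion, and let the color that entered $c$ be the new $o_j$. The $O$ colors are still distinct, the words are still reduced, and the displayed equations still hold. These are the only properties just used, so we can continue until no crossing remains. By fact~\ref{Cht}, $\beta=1$.
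\end{proof}

\section{Corollaries}\label{cors}

\subsection{Arrow diagrams and Lie bialgebras}
Bartholdi, Enriquez, Etingof and Rains \cite[section 5]{BEER} consider a map $\zeta_n$ from $\fp_n$ (their $\mathfrak{qtr}_n$) to Enriquez's universal algebra $U_n^{\rm univ}$. Every representation of $\fp_n$ given by a solution of the classical Yang--Baxter equation factors through it. They ask whether $\zeta_n$ is injective. Since $W_N$ is such a representation, proposition~\ref{inj} answers the question.

\begin{corollary}
The map $\zeta_n$ is injective, and so is its extension $\A_n\to U_n^{\rm univ}$.
\end{corollary}

Proposition~\ref{inj} also shows that the surjection of fact~\ref{weights} is an isomorphism. This recovers a theorem of Lee \cite{Lee}, which we have not used.

\begin{remark}\label{nonpure}
The full virtual braid group is $vP_n\rtimes S_n$. The $J_{N,\kappa}$ extend to it, with $S_n$ permuting the tensor factors $V^{\otimes\kappa_i}$. The value of $J_{2,(1,\dots,1)}$ at $\hbar=0$ determines the permutation. So theorem~\ref{main} holds for all virtual braids.
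\end{remark}

\subsection{The limits of a fixed $gl(N)$}
All words in the letters with second index $n$ are normal. By proposition~\ref{cable}, the arrows $a_{nj}=t_{jn}-a_{jn}$ therefore generate a free associative subalgebra of $\A_n$. A nonempty reduced word in the $\sigma_{nj}$ has a nonzero lowest nonconstant term in its Magnus expansion, and by proposition~\ref{inj} some $J_N$ detects it. So $\sigma_{n1},\dots,\sigma_{n,n-1}$ freely generate a free group.

\begin{proof}[Proof of theorem~\ref{limits}]
(1) The element is nontrivial by what was just said. For $gl(2)$, with suitably normalized Chevalley generators $E$ and $F$, the $R$-matrix has the form
\[
R=\Theta K,\qquad\Theta=\sum_kc_kE^k\otimes F^k,\qquad K=\exp\Bigl(\frac\hbar2\sum_pe_{pp}\otimes e_{pp}\Bigr)
\]
(see \cite[chapter XVII]{Kas}). Let $i,j<5$ be distinct. Conjugation by $K_{5i}$ multiplies $E$ in factor $5$ by an element of factor $i$, and fixes factor $j$. Hence $R_{5i}R_{5j}=T_{ij}K_{5i}K_{5j}$, where $T_{ij}$ lies in the closed subalgebra $B_{ij}=B_{ji}$ generated by factors $i$ and $j$ and by $E$ in factor $5$. Since $K_{5i}$ and $K_{5j}$ commute,
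\[
(R_{5i},R_{5j})=T_{ij}T_{ji}^{-1}\in B_{ij}.
\]
The algebras $B_{12}$ and $B_{34}$ commute, so the double commutator is $1$.

(2) The $R$-matrix is a sum of a part that is diagonal on weight vectors and of terms that raise the weight in the first factor. Take a basis of tensor products of weight vectors, ordered by the weight in factor $n$. In this basis all $J_{N,\kappa}(\sigma_{nj})$ are triangular. So any finite direct sum of the $J_{N,\kappa}$ maps the free group $\langle\sigma_{n1},\sigma_{n2}\rangle$ to a solvable group, and is not injective.

(3) Let $\ell$ be an iterated bracket of the $N$ elements
\[
[a_{n1},a_{n2}],\ [a_{n3},a_{n4}],\ \dots,\ [a_{n,2N-1},a_{n,2N}].
\]
The first leg of $r$ is upper triangular. So the $n$th leg of $W_N(\ell)$ is an iterated bracket of $N$ strictly upper triangular $N\times N$ matrices, which is zero. Thus $\ell\,a_{n1}^{m-2N}$ is a nonzero element of degree $m$ killed by $W_N$. By proposition~\ref{inj} and fact~\ref{weights}, some invariant of type $m$ coming from $gl(m+1)$ has a weight system that is nonzero on this element. That invariant is not a combination of the coefficients of $\hbar^0,\dots,\hbar^m$ in the $J_{N,\kappa}$.
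\end{proof}

\end{document}
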